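\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{IMThm}{Main Theorem}
\newtheorem{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}^3_1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathrm{H}^2}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Entire Weingarten Surfaces]{Entire Elliptic Weingarten Surfaces in Lorentzian 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the entire space-like surfaces in Lorentzian $\E$ that satisfy an arbitrary elliptic Weingarten relation, without assuming uniform ellipticity, concavity or completeness. We prove that all of them are convex. If planes satisfy the relation they are its only entire solutions, and otherwise a solution is determined by its domain of dependence. Every regular domain other than a wedge occurs if and only if the relation bounds a region of infinite area in the plane of the radii of curvature. Finally, a weaker integral condition is shown to be necessary and sufficient for the existence of a solution in every flat spatially compact spacetime of genus at least two.
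\end{abstract}

\maketitle

\section{Weingarten Surfaces in $\E$}

Let $\E$ be $\R^3$ with the Lorentzian inner product $dx^2+dy^2-dt^2$, and let $\Hy$ be the hyperboloid of future-pointing unit vectors. A space-like surface $S$ has a unit normal $\nu:S\to\Hy$ and a shape operator $A=d\nu$, with eigenvalues $\lambda_1\geq\lambda_2$. Its Gauss curvature is $K=-\lambda_1\lambda_2$. We call $S$ {\it entire} if it is the graph $t=u(x,y)$ of a smooth function on the whole plane with $|Du|<1$. This property is invariant under isometries. Complete space-like surfaces are entire, but entire surfaces need not be complete.

The normal lines of $S$ form a Lagrangian surface in the space $\mathrm{T}\Hy$ of time-like lines. Guilfoyle and Klingenberg \cite{gk} showed that the neutral K\"ahler metric induces a flat metric on this surface precisely when $S$ is Weingarten, that is, when $\lambda_1$ and $\lambda_2$ are functionally related. Their characterisation is local. Our aim is to find the global solutions when the relation is elliptic.

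An {\it elliptic relation} is an equation
\begin{equation}\label{e:rel}
\lambda_2=f(\lambda_1),
\end{equation}
where $f$ is a smooth involution of an unbounded open interval $I$ with $f'<0$. This covers every component of a curve $W(\lambda_1,\lambda_2)=0$, where $W$ is smooth and symmetric and $W_{\lambda_1}W_{\lambda_2}>0$ along the curve ({\it cf.} \cite{fgm}). A {\it solution} is a space-like surface satisfying (\ref{e:rel}). The function $f$ has a unique fixed point $\alpha$, and after reversing time we may assume that $\alpha\geq0$.

Calabi \cite{calabi} proved that entire maximal surfaces are planes, and Treibergs \cite{treibergs}, building on Cheng and Yau \cite{cy}, that entire surfaces of constant mean curvature are convex. We show that ellipticity alone is responsible for both facts:

\begin{IMThm}
An entire solution of an elliptic relation has $K\leq0$. It is a plane if $\alpha=0$, and it is convex if $\alpha>0$.
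\end{IMThm}

For $\alpha>0$ there are many entire solutions. Put $n_\theta=(\cos\theta,\sin\theta,1)$. The {\it null support function} of $S$ is the lower semicontinuous function
\[
\phi_S:S^1\to\R\cup\{+\infty\},\qquad\qquad \phi_S(\theta)=\sup_{p\in S}\langle p,n_\theta\rangle .
\]
Any lower semicontinuous $\phi:S^1\to\R\cup\{+\infty\}$ defines an open convex set
\[
D_\phi=\{p\in\E:\langle p,n_\theta\rangle<\phi(\theta)\mbox{ for all }\theta\}.
\]
This is a {\it regular domain} if $\phi$ is finite at two points or more, and a {\it wedge} if it is finite at exactly two. For convex entire $S$, the set $D_S=D_{\phi_S}$ is the domain of dependence of $S$. Our central result is:

\begin{IMThm}
Let $\alpha>0$. An entire solution is determined by its null support function.
\begin{enumerate}
\item[(a)] If $0\in I$, the functions that occur are exactly the lower semicontinuous ones that are finite at two points or more, and every entire solution is complete.
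\item[(b)] If $0\notin I$, the functions that occur are finite at three points or more. Every such lower semicontinuous function occurs iff
\begin{equation}\label{e:A}
\int^\infty\frac{d\lambda}{\lambda^2f(\lambda)}=\infty .
\end{equation}
\end{enumerate}
\end{IMThm}

In terms of the radii of curvature $r_i=1/\lambda_i$, condition (\ref{e:A}) says that the part of the positive quadrant below the curve (\ref{e:rel}) has infinite area.

Two cases of this theorem are known. Entire surfaces of constant mean curvature were classified by Bonsante, Seppi and Smillie \cite{bss2}, after work of Treibergs \cite{treibergs} and Choi and Treibergs \cite{ct}. The same authors treated constant Gauss curvature in \cite{bss1}, after work of Hano and Nomizu \cite{hn}, Li \cite{li}, Guan, Jian and Schoen \cite{gjs} and Bonsante and Seppi \cite{bs}. Those proofs use the particular structure of the mean curvature and Monge-Amp\`ere equations, which a general relation lacks.

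A different threshold governs the existence of closed solutions. By a {\it flat spatially compact spacetime} we mean a future-complete, maximal globally hyperbolic, flat 3-manifold with a closed orientable Cauchy surface of genus at least two. These contain Cauchy surfaces of constant mean curvature \cite{amt} and of constant Gauss curvature \cite{bbz}. Recall that a continuous function $\phi$ is {\it Zygmund} if $|\phi(\theta+s)+\phi(\theta-s)-2\phi(\theta)|\leq C|s|$.

\begin{IMThm}
Let $\alpha>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] Either $0\in I$, or
\begin{equation}\label{e:B}
\int^\infty\frac{d\lambda}{\sqrt{\lambda^3f(\lambda)}}=\infty .
\end{equation}
\item[(b)] Every Zygmund function is the null support function of an entire solution.
\item[(c)] Every flat spatially compact spacetime contains a Cauchy surface that is a solution.
\end{enumerate}
\end{IMThm}

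For example, suppose that $|K|\sim(\log\lambda_1)^a$ as $\lambda_1\to\infty$. Then all regular domains other than wedges occur iff $a\leq1$, and all the spacetimes occur iff $a\leq2$. When (\ref{e:A}) fails we do not determine the exact set of functions that occur.

Our estimates come from counting the nodal domains of the difference between a solution and an osculating surface of revolution. The idea is that of Finn and Osserman \cite{fo}, who compared minimal graphs with Scherk's surface. Invariant surfaces were used as barriers for constant Gauss curvature in \cite{bs,bss1}, and comparison by means of the maximum principle at infinity appears for constant mean curvature in \cite{bss2}. Condition (\ref{e:B}) is of the kind found by V\'azquez \cite{vazquez} for the strong maximum principle.

The next section develops the comparison tools and the surfaces of revolution. Section 3 contains the proofs of the Main Theorems, and ends by showing that the solutions of the dilated relations foliate each regular domain.

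\section{Comparison of Space-like Surfaces}

\subsection{Tangency}

The map $\lambda\mapsto\lambda-f(\lambda)$ is a diffeomorphism of $I$ onto $\R$, and $\lambda+f(\lambda)$ is an even function of it. So (\ref{e:rel}) can be written
\begin{equation}\label{e:psi}
\tr A=\Psi\left((\tr A)^2-4\det A\right)
\end{equation}
with $\Psi$ smooth. For a graph this is an equation in $Du$ and $D^2u$, which is elliptic at each solution since $f'<0$. If two solutions have the same first and second derivatives at a point, then near that point their difference satisfies a linear elliptic equation with smooth coefficients and no zeroth order term. We use two standard consequences of ellipticity.

\vspace{0.05in}
\noindent{\bf (T)} {\it If two solutions touch, one lying locally on one side of the other, then they coincide near the point of contact.} Indeed, their shape operators there are ordered, hence equal because $f$ decreases, and the strong maximum principle applies.

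\vspace{0.05in}
\noindent{\bf (E)} {\it If solutions over a disc have $|Du|\leq1-\eta$ and $(\lambda_1,\lambda_2)$ in a compact part of the graph of $f$, then all derivatives of $u$ are uniformly bounded on smaller discs.} Indeed, each first derivative of $u$ satisfies a linear uniformly elliptic equation in two variables with bounded right hand side. It is therefore bounded in $C^{1,\gamma}$ \cite[Theorem 12.4]{gt}, and Schauder theory does the rest.

\begin{Lem}\label{l:nodal}
Let $Q$ be a closed topological disc whose interior is a plane domain, and let $u$ be a solution over the interior. Let $m$ be a $C^1$ function there, with $|Dm|\leq1$, which is a smooth solution where $|Dm|<1$. Suppose that $v=u-m$ extends continuously to a map $Q\to[-\infty,\infty)$, is not identically zero, and vanishes together with its first and second derivatives at an interior point $o$. Then $\{v>0\}\cap\partial Q$ has at least three components.
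\end{Lem}
\begin{proof}
Near any critical point of $v$ the function $m$ is a smooth solution. By unique continuation, the set of interior points at which $v$ vanishes to infinite order is open and closed, and so it is empty. The first non-zero Taylor term of $v$ at $o$ is therefore a harmonic polynomial of degree $k\geq3$, in suitable linear coordinates. Thus $2k$ short segments issue from $o$ on which $v$ is alternately positive and negative.

Consider the component of $\{v\neq0\}$ in $Q$ that contains one of these segments. If it missed $\partial Q$, then $|v|$ would attain a maximum in it. By (T), applied after a vertical translation, $v$ would be constant on the component, which is absurd as $v(o)=0$. So each segment extends to an arc that reaches $\partial Q$ and along which $v$ keeps its sign.

If two positive arcs ended in the same component of $\{v>0\}\cap\partial Q$, there would be a Jordan curve in $\{v>0\}\cup\{o\}$ enclosing the beginning of a negative arc. That arc could not reach $\partial Q$. Hence there are at least $k$ components.
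\end{proof}

\subsection{Domains of dependence}

For a convex entire surface $S$, let $S^+$ be the closed region above it. This set is convex and contains the causal future of each of its points. Since the tangent planes of $S$ are space-like, $S^+\subset D_S$.

\begin{Lem}\label{l:time}
Let $S$ be convex and entire, with $\lambda_1\geq\alpha>0$.
\begin{enumerate}
\item[(a)] The causal future of a compact subset of $D_S$ meets the region on or below $S$ in a compact set.
\item[(b)] If $o\in D_S$, every point of $S$ in the future of $o$ is at Lorentzian distance at most $1/\alpha$ from $o$. In particular $o+\alpha^{-1}\Hy\subset S^+$.
\item[(c)] The function $\phi_S$ is finite at two points or more.
\end{enumerate}
\end{Lem}
\begin{proof}
Write points as $(z,t)$ with $z\in\R^2$. If (a) fails, there are points $(z_j,t_j)\to o=(z_0,t_0)\in D_S$ and $z_j'\to\infty$ with $u(z_j')\geq t_j+|z_j'-z_j|$. We may assume that $z_j'/|z_j'|\to e=(\cos\theta,\sin\theta)$. For any $z$,
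\[
u(z)\geq t_j+|z_j'-z_j|-|z_j'-z|\longrightarrow t_0+(z-z_0)\cdot e .
\]
Thus $\phi_S(\theta)\leq\langle o,n_\theta\rangle$, a contradiction.

By (a), if $o$ lies below $S$ then the distance from $o$ attains a maximum $d>0$ on $S$. There the hyperboloid $o+d\,\Hy$ touches $S$ from above, so $\alpha\leq\lambda_1\leq1/d$. This proves (b).

If (c) failed, $D_S$ would be all of $\E$ or the future of a null plane. It would then contain points in the past of a given point of $S$ at arbitrarily large distance, contrary to (b).
\end{proof}

\begin{Lem}\label{l:par}
Let $S$ be convex and entire, and let $a>0$. The parallel surface $S^a=\{p+a\nu(p)\}$ is complete, convex and entire. It has radii $r_i+a$ and the same null support function as $S$, and
\begin{equation}\label{e:par}
S^+=\{q:q+a\Hy\subset(S^a)^+\}.
\end{equation}
\end{Lem}
\begin{proof}
The immersion $p+a\nu$ has differential $1+aA$ and normal $\nu$. A path of finite length on $S^a$ corresponds to a path of finite length on $S$ whose Gauss image has finite length. The normal is then bounded along it, so it has finite Euclidean length and stays in a compact part of $S$. Hence $S^a$ is complete and entire, and it is convex with the stated radii.

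The set $(S^a)^+$ is the intersection of the half-spaces $\langle\cdot,\nu(p)\rangle\leq\langle p,\nu(p)\rangle-a$, which gives (\ref{e:par}). So $S^++a\Hy\subset(S^a)^+\subset S^+$. As $\sup_{\Hy}\langle\cdot,n_\theta\rangle=0$, the null support functions agree.
\end{proof}

The first part of this proof also shows that an entire surface with bounded principal curvatures is complete. In what follows, the pair of radii $r_1\leq r_2$ of a convex surface is regarded as a point of the compact square $[0,\infty]^2$.

\begin{Thm}\label{t:comp}
Let $S$ and $\tilde S$ be convex and entire, with $\phi_{\tilde S}\leq\phi_S$ and with $\lambda_1\geq\alpha>0$ on $S$. If $\tilde S\not\subset S^+$, then there are $d>0$ and points $(r_1,r_2)$, $(\tilde r_1,\tilde r_2)$ in the closures of the sets of radii of $S$ and $\tilde S$ such that
\[
r_1\geq\tilde r_1+d\qquad\qquad r_2\geq\tilde r_2+d .
\]
\end{Thm}
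\begin{proof}
By Lemma \ref{l:par} we may replace both surfaces by their parallel surfaces at distance $1$, decreasing $\alpha$ accordingly. They are then complete, with shape operators between $0$ and $1$. Since $\tilde S$ is simply connected with $-1\leq K\leq0$, it carries a proper smooth function $\chi\geq0$ with bounded gradient and Hessian.

Consider the pairs $(p,q)\in\tilde S\times S$ with $q$ in the causal future of $p$, and put
\[
Z(p,q)=-\tfrac12\langle q-p,q-p\rangle .
\]
By hypothesis $\sup Z>0$. As $\tilde S\subset D_S$, Lemma \ref{l:time} shows that $Z$ is bounded and that $Z-\epsilon\chi(p)$ attains a maximum for each $\epsilon>0$. At the maximum write $Z=d^2/2$. Then $d$ stays between positive constants as $\epsilon\to0$.

The vanishing of the first derivatives says that $q-p=d\,\nu(q)$, and that the part of $q-p$ tangent to $\tilde S$ has length $O(\epsilon)$. So $\nu(q)$ and $\tilde\nu(p)$ are at distance $O(\epsilon)$ in $\Hy$. Now move $q$ and $p$ along geodesics with initial velocities $\zeta$ and $\tilde\zeta$. The second derivative gives
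\[
-\langle\zeta-\tilde\zeta,\zeta-\tilde\zeta\rangle+d\langle A\zeta,\zeta\rangle-d\,(1+O(\epsilon^2))\langle\tilde A\tilde\zeta,\tilde\zeta\rangle\leq C\epsilon|\tilde\zeta|^2 .
\]
Make $\nu(q)$ vertical by an isometry and let $\epsilon\to0$ along a subsequence. We obtain $d>0$ and symmetric matrices $A,\tilde A\geq0$ with
\[
d\langle A\zeta,\zeta\rangle\leq|\zeta-\tilde\zeta|^2+d\langle\tilde A\tilde\zeta,\tilde\zeta\rangle
\]
for all $\zeta,\tilde\zeta\in\R^2$. The choice $\tilde\zeta=(1+d\tilde A)^{-1}\zeta$ yields $A\leq\tilde A(1+d\tilde A)^{-1}$. Comparing eigenvalues gives the result.
\end{proof}

For a relation with $\alpha>0$, let $\mathcal{R}\subset[0,\infty]^2$ be the closure of the set of radii $(r_1,r_2)$ with $\lambda_1\geq\lambda_2=f(\lambda_1)\geq0$. Along $\mathcal{R}$ we have $r_1\leq1/\alpha$, and $r_2$ is a strictly decreasing function of $r_1$. No two of its points satisfy the inequalities of Theorem \ref{t:comp}, and therefore:

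\begin{Cor}\label{c:comp}
If $S$ and $\tilde S$ are convex entire solutions of the same relation with $\alpha>0$, and $\phi_{\tilde S}\leq\phi_S$, then $\tilde S\subset S^+$.
\end{Cor}

\subsection{Surfaces of revolution}

A graph $t=\sqrt{\rho(x)^2+y^2}$, with $\rho>0$ and $|\rho'|<1$, is invariant under the boosts that fix the $x$-axis. Its principal curvatures along the orbits and along the profile are $1/(\rho\sqrt{1-\rho'^2})$ and $\rho''/(1-\rho'^2)^{3/2}$. We consider the even solutions
\begin{equation}\label{e:ode}
\rho''=(1-\rho'^2)^{3/2}f\left(\frac{1}{\rho\sqrt{1-\rho'^2}}\right),\qquad\rho(0)=r,\qquad\rho'(0)=0 .
\end{equation}

For the rest of this section let $\alpha>0$ and $0\notin I$. Put
\[
h(r)=f(1/r)\qquad\qquad R(r)=1/h(r).
\]
Then $h$ is increasing, $R$ is a decreasing involution, and the relation reads $r_2=R(r_1)$. Conditions (\ref{e:A}) and (\ref{e:B}) become
\[
\int_0R(r)\,dr=\infty\qquad\mbox{and}\qquad\int_0\sqrt{R(r)/r}\;dr=\infty .
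\]
Either of them forces $I=(0,\infty)$. In that case the first is equivalent to $\int^\infty R\,dr=\infty$, by the symmetry of the region below the graph of $R$.

Moreover (\ref{e:A}) implies (\ref{e:B}). Indeed, if the second integral converges then $rR(r)$ is bounded near $0$, by monotonicity, so that $R\leq C\sqrt{R/r}$ there.

\begin{Lem}\label{l:slow}
Assume (\ref{e:B}). If $0\leq\rho''\leq6h(6\rho)$, $\rho(0)=\epsilon>0$ and $\rho'(0)=0$, then $\rho$ and $\rho'$ tend to zero as $\epsilon\to0$, uniformly on bounded intervals.
\end{Lem}
\begin{proof}
Integration gives $\rho'^2\leq12\rho\,h(6\rho)$, while $\int_0d\rho/\sqrt{\rho\,h(6\rho)}=\infty$.
\end{proof}

\begin{Prop}\label{p:neck}
For $0<r<1/\alpha$, equation (\ref{e:ode}) defines a convex entire solution $N_r$, with null support function $L(r)|\cos\theta|$ for some $L(r)\in(0,\infty)$. If (\ref{e:B}) holds, then $\rho\to0$ locally uniformly as $r\to0$. If (\ref{e:B}) fails, then $L$ is bounded.
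\end{Prop}
\begin{proof}
Put $\rho'=\tanh\sigma$. The orbit radius is $r_1=\rho/\cosh\sigma$, the profile radius is $r_2=R(r_1)$, and
\[
\frac{dx}{d\sigma}=r_2\cosh\sigma\qquad\quad\frac{d\rho}{d\sigma}=r_2\sinh\sigma\qquad\quad\frac{dr_1}{d\sigma}=(r_2-r_1)\tanh\sigma .
\]
Thus $r_1$ increases for $\sigma>0$ and stays below $1/\alpha$, so that $1/\alpha<r_2\leq R(r)$. The solution exists for all $\sigma$, and $x\to\infty$. The null support function is $L|\cos\theta|$, where
\[
L=\sup\,(x-\rho)=\int_0^\infty r_2e^{-\sigma}d\sigma-r .
\]
If (\ref{e:B}) holds, then $0\leq\rho''\leq h(\rho)$ and Lemma \ref{l:slow} applies.

Suppose that (\ref{e:B}) fails. For $0\leq\sigma\leq1$ we have $\rho\leq2/\alpha$ and $\rho''\geq\frac14h(\rho/2)$, whence $\rho'^2\geq\frac14(\rho-r)\,h((\rho-r)/4)$. Therefore
\[
\int_0^1r_2\,d\sigma\leq x|_{\sigma=1}\leq2\int_0^{2/\alpha}\frac{d\tau}{\sqrt{\tau h(\tau/4)}}<\infty .
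\]
For $\sigma\geq1$ we use $r_2=r_1+\coth\sigma\,dr_1/d\sigma$, which bounds the remaining part of the integral by $(1+\coth1)/\alpha$.
\end{proof}

The function $L|\cos\theta|$ is the null support function of the segment $[-L,L]$ of the $x$-axis. Applying Corollary \ref{c:comp} to a copy of $N_r$ gives:

\begin{Cor}\label{c:seg}
Let $S$ be a convex entire solution, and suppose that $D_S$ contains a space-like segment of length $2L(r)$ with midpoint $o$. Then $o+r\nu\in S^+$ for each $\nu\in\Hy$ orthogonal to the segment.
\end{Cor}

We also need surfaces with a null axis. In the coordinates
\[
X=y\qquad\qquad U=\frac{t-x}{\sqrt2}\qquad\qquad V=\frac{t+x}{\sqrt2}
\]
the metric is $dX^2-2\,dU\,dV$. The null rotations $(X,U,V)\mapsto(X+cU,U,V+cX+\frac12c^2U)$ preserve the graphs
\begin{equation}\label{e:null}
V=\frac{X^2}{2U}+\psi(U),\qquad U>0 .
\end{equation}
Write $\psi'=-\frac12e^{2\sigma}$. Along $X=0$ the normal has components $(U,V)=(e^{-\sigma},\frac12e^\sigma)$. Denoting the orbit radius by $r_2$ and the profile radius by $r_1$, we find
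\begin{equation}\label{e:null2}
r_2=Ue^\sigma\qquad\qquad\frac{dU}{d\sigma}=-r_1e^{-\sigma}\qquad\qquad\frac{d\psi}{d\sigma}=\tfrac12r_1e^\sigma .
\end{equation}

\begin{Prop}\label{p:null}
Assume (\ref{e:A}). For each $a>0$ there is a solution of the form (\ref{e:null}), with $\psi$ defined and decreasing on $(1/a,\infty)$, such that $\psi\to\infty$ as $U\to1/a$ and $\psi'\to0$ as $U\to\infty$.
\end{Prop}
\begin{proof}
By (\ref{e:null2}) we must solve $dr_2/d\sigma=r_2-R(r_2)$. Take a solution with $r_2>1/\alpha$. It exists for all $\sigma$, tends to $1/\alpha$ as $\sigma\to-\infty$, and grows exponentially as $\sigma\to\infty$. Since $d\log U/d\sigma=-r_1/r_2$, the function $U=r_2e^{-\sigma}$ decreases from $\infty$ to a positive limit. A translation of $\sigma$ makes this limit $1/a$. For large $\sigma$ we have $r_1\geq R(2e^\sigma/a)$, and so $\psi\to\infty$ because $\int^\infty R\,dr=\infty$.
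\end{proof}

\section{Entire Weingarten Surfaces}

\subsection{Convexity}

\begin{Main}
An entire solution of an elliptic relation has $K\leq0$. It is a plane if $\alpha=0$, and it is convex if $\alpha>0$.
\end{Main}
\begin{proof}
To prove that $K\leq0$ we ignore the sign of $\alpha$, and reverse time if necessary so that $I$ is unbounded above. Suppose that $\lambda_1>0>\lambda_2$ at some point, and put $r=1/\lambda_1$. Choose coordinates in which this point is $(0,0,r)$, its tangent plane is horizontal, and the $y$-axis is the principal direction of $\lambda_1$.

Let $\rho$ solve (\ref{e:ode}). As $x$ increases from $0$, both $\rho$ and $\rho'$ decrease. So the argument of $f$ increases and remains in $I$, and $\rho''$ remains negative. By concavity, either $\rho\to0$ or $\rho'\to-1$ at a finite value of $x$. In the second case continue $\rho$ with slope $-1$ until it vanishes. We obtain an even function, positive and $C^1$ on an interval $(-x_0,x_0)$, with $\rho(\pm x_0)=0$.

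On the strip $|x|<x_0$ the function $m=\sqrt{\rho^2+y^2}$ is $C^1$. It is a solution where $|\rho'|<1$, and $|Dm|=1$ elsewhere. It agrees with $u$ to second order at the origin.

Let $Q$ be the closed strip with two points added at $y=\pm\infty$. For $|x|,|x'|\leq x_0$ and $s>0$,
\[
u(x,y+s)-(y+s)\leq u(x',y)-y+\sqrt{4x_0^2+s^2}-s .
\]
Hence, as $y\to\infty$, the function $u-y$ tends uniformly in $x$ to its infimum over the strip, which may be $-\infty$. The same holds for $u+y$ as $y\to-\infty$. Since $m-|y|\to0$ at both ends, $v=u-m$ extends continuously to $Q$.

On each edge of the strip $v=u-|y|$, which is strictly increasing for $y<0$ and strictly decreasing for $y>0$. So $v$ is not identically zero, and $\{v>0\}\cap\partial Q$ has at most two components. This contradicts Lemma \ref{l:nodal}, and thus $\lambda_1\lambda_2\geq0$ everywhere.

If $\alpha=0$, then $\lambda_1\lambda_2<0$ unless $A=0$, so the surface is a plane. If $\alpha>0$, then $\lambda_1\geq\alpha$ gives $\lambda_2\geq0$.
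\end{proof}

\subsection{Limits of solutions}\label{s:lim}

In this subsection and the next, $\alpha>0$, $0\notin I$ and (\ref{e:B}) holds.

Let $D=D_\phi$, where $\phi$ is finite at three points or more. Let $S_n$ be entire solutions with $D_{S_n}\subset D$, such that each compact subset of $D$ lies in $D_{S_n}$ for large $n$. Their height functions $u_n$ are convex and $1$-Lipschitz. They are bounded below by $\partial D$ and, by Lemma \ref{l:time}, above by a fixed hyperboloid. After passing to a subsequence, they converge locally uniformly to a convex function $u$. Denote its graph by $S$.

Then $S\subset\overline D$, and $o+\alpha^{-1}\Hy\subset S^+$ for every $o\in D$. A lower semicontinuous function on the circle is the supremum of the functions $\langle o,n_\theta\rangle$ that lie strictly below it. Hence $\phi_S=\phi$.

\begin{Thm}\label{t:lim}
If $S\subset D$, then $u_n\to u$ smoothly on compact sets, and $S$ is an entire solution.
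\end{Thm}
\begin{proof}
Since $\phi_S=\phi$ and $S\subset D$, no null support plane touches $S$. All subgradients of $u$ therefore have length less than $1$. On each compact set it follows that $|Du_n|\leq1-\eta$ for some $\eta>0$ and all large $n$.

Next, $S$ contains no half-line. Otherwise choose coordinates in which it contains $\{x\leq0,\;y=t=0\}$ and $u\geq0$. As $D$ is open and convex, it contains the half-line $\{x\leq0,\;y=0,\;t=-c\}$ for some $c>0$. Fix $r<\min(c,1/\alpha)$ and a segment of length $2L(r)$ on this half-line. The segment lies in $D_{S_n}$ for large $n$. By Corollary \ref{c:seg}, a fixed point at height $r-c<0$ lies in $S_n^+$, and hence in $S^+$. This is a contradiction.

By (E), it remains to bound $\lambda_1$ on compact sets. Suppose that $1/\lambda_1=r_n\to0$ at a bounded sequence of points of $S_n$. The normals there are bounded. So after applying a convergent sequence of isometries we may assume that the points are $(0,0,r_n)$, with horizontal tangent planes and with the principal direction of $\lambda_1$ along the $y$-axis. Now $u\geq0$ and $u(0,0)=0$. The height function $m_n$ of $N_{r_n}$ agrees with $u_n$ to second order at the origin, and $m_n\to|y|$ locally uniformly by Proposition \ref{p:neck}.

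As $S$ contains no half-line, there are $\ell,c>0$ with $u(\pm\ell,0)\geq4c$. As $u(0,\pm1)<1$, we can choose $Y>c$ so large that
\[
u(x,\pm Y)\leq u(0,\pm1)+\sqrt{\ell^2+(Y-1)^2}<Y\qquad\mbox{for }|x|\leq\ell .
\]
Let $Q=[-\ell,\ell]\times[-Y,Y]$ and $v_n=u_n-m_n$, with $n$ large. Then $v_n<0$ on the sides $y=\pm Y$. On the sides $x=\pm\ell$ we have $v_n>0$ for $|y|\leq c$. On the rest of these two sides $|\partial_ym_n|\to1$ uniformly, while $|Du_n|\leq1-\eta$, so $v_n$ is strictly decreasing in $|y|$. Thus $\{v_n>0\}\cap\partial Q$ has exactly two components, contrary to Lemma \ref{l:nodal}.
\end{proof}

The limit can therefore degenerate only by touching $\partial D$. The next two propositions restrict this.

\begin{Prop}\label{p:edge}
No point of $S$ lies on two distinct null planes $\langle\cdot,n_\theta\rangle=\phi(\theta)$.
\end{Prop}
\begin{proof}
Otherwise we may assume that the point is the origin and that the planes are $t=\pm y$. Then $u_n>|y|$. A third null plane gives, after a reflection in $x$ if necessary, a number $x_1>0$ with $u_n(x_1,y)\geq1$ for all $y$ and $n$. Define
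\[
g_n(x,s)=\min_y\left(u_n(x,y)\cosh s-y\sinh s\right)\qquad\qquad\mu_n(x)=\min_s\,e^{s^2}g_n(x,s).
\]
The function $g_n$ is positive, and $\log g_n$ is $1$-Lipschitz in $s$. So the second minimum is attained, and only where $|s|\leq\frac12$. Moreover $\mu_n(x_1)>\frac12$ and $\mu_n(0)\leq u_n(0,0)\to0$.

Let $\rho''=5h(6\rho)$ with $\rho(-1)=\epsilon$ and $\rho'(-1)=0$. By Lemma \ref{l:slow} we can fix $\epsilon>0$ so that $\rho\leq\frac12$ and $0\leq\rho'\leq\frac12$ on $[-1,x_1]$. For large $n$, the function $\mu_n-\rho+\epsilon$ is positive at both ends of this interval and negative at $0$. Hence there is $c>0$ such that $\mu_n\geq\rho-c$, with equality at an interior point $x_*$. In other words,
\[
g_n\geq G(x,s):=(\rho(x)-c)\,e^{-s^2},
\]
with equality at a point $(x_*,s_*)$ where $|s_*|\leq\frac12$ and $G>0$.

Put $q=G-G_{ss}=(3-4s^2)G$. At that point
\[
0<q\leq3\rho\qquad\quad G_{xx}\geq\tfrac12\rho''\qquad\quad|G_x|\leq\tfrac12\qquad\quad|G_{xs}|\leq\tfrac12 .
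\]
Near $(x_*,s_*)$ consider the surface
\[
(x,s)\longmapsto\left(x,\;G\sinh s-G_s\cosh s,\;G\cosh s-G_s\sinh s\right).
\]
It satisfies $t\cosh s-y\sinh s=G$, so it lies on or below $S_n$. It passes through the point of $S_n$ that realises $g_n(x_*,s_*)$, because there $t\cosh s-y\sinh s-G(x_*,s)$ has a zero minimum at $s=s_*$. Its fundamental forms at that point are
\begin{align*}
\mathrm{I}&=(1-G_x^2)\,dx^2+(q\,ds-G_{xs}\,dx)^2\leq2\,(dx^2+q^2ds^2),\\
\mathrm{II}&=\frac{G_{xx}\,dx^2+q\,ds^2}{\sqrt{1-G_x^2}}\geq G_{xx}\,dx^2+q\,ds^2 .
\end{align*}
So its principal curvatures, and hence those of $S_n$, are in some order at least $\rho''/4$ and $1/(6\rho)$. The relation then gives $\rho''\leq4h(6\rho)$, a contradiction.
\end{proof}

\begin{Prop}\label{p:inside}
If (\ref{e:A}) holds, then $S\subset D$.
\end{Prop}
\begin{proof}
Otherwise $S$ meets a null plane $\langle\cdot,n_\theta\rangle=\phi(\theta)$, which we take to be $U=0$. Write
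\[
S^+=\{V\geq\Phi(X,U)\}\qquad\qquad S_n^+=\{V\geq\Phi_n(X,U)\}.
\]
The functions $\Phi$ and $\Phi_n$ take values in $(-\infty,\infty]$, and are lower semicontinuous and non-increasing in $U$. We have $\Phi_n(X,0)=\infty$, while $\Phi(X,0)$ is finite somewhere.

Two further null planes give $\Phi(X,0)\geq\max(c_1X,c_2X)-C$ with $c_1<c_2$. Choose a function $P(X)$ with $P''>0$ whose slopes lie in a compact subinterval of $(c_1,c_2)$. Then $\Phi(X,0)-P(X)$ attains a finite minimum. After a translation and a null rotation, we may therefore assume that for some $a,\eta>0$
\[
\Phi(0,0)=0\qquad\qquad\Phi(X,0)\geq aX^2\quad\mbox{for }|X|\leq\eta .
\]

Put $\delta=a\eta^2/8$. The points of the plane $U=0$ with $|X|\leq\eta$ and $V=\frac12aX^2-\delta$, together with the two points where $X=\pm\eta$ and $V=\frac12a\eta^2+3\delta$, form a compact set disjoint from $S^+$. The same is true of its translate to the plane $U=U_0$, for some small $U_0>0$. So for large $n$
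\begin{equation}\label{e:bdry}
\Phi_n(X,U_0)>\tfrac12aX^2-\delta\qquad\qquad\Phi_n(\pm\eta,U)>\tfrac12a\eta^2+3\delta
\end{equation}
whenever $|X|\leq\eta$ and $0\leq U\leq U_0$.

Take $\psi$ from Proposition \ref{p:null}. By its limiting behaviour, there is $U_1>1/a$ with $\psi(U_1)-\psi(U_1+U_0)=4\delta$. The graph of
\[
\Xi(X,U)=\frac{X^2}{2(U+U_1)}+\psi(U+U_1)-\psi(U_1)+3\delta
\]
is a solution. By (\ref{e:bdry}), $\Phi_n>\Xi$ on the boundary of the rectangle $[-\eta,\eta]\times[0,U_0]$. If $\Phi_n-\Xi$ had a non-positive minimum on the rectangle, then the set of minimum points would be open by (T), applied after a translation in $V$. It is also closed and misses the boundary, which is impossible. Hence $\Phi_n>\Xi$ on the whole rectangle.

Finally, fix $U\in(0,U_0)$ so small that $\Xi(0,U)>\delta$. The point $(0,U,\delta)$ is in the time-like future of the origin, so it is interior to $S^+$. It therefore lies in $S_n^+$ for large $n$, and $\Phi_n(0,U)\leq\delta<\Xi(0,U)$. This is a contradiction.
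\end{proof}

\subsection{Normal congruences}

We construct solutions from their normal lines. For a function $w$ on $\Hy$ put
\[
B(w)=\nabla^2w-w\,\mathrm{Id}.
\]
The Lagrangian section $\nabla w$ of $\mathrm{T}\Hy$ is the normal congruence of the map $\nu\mapsto\nabla w-w\nu$, whose differential is $B(w)$. Suppose that the eigenvalues of $B(w)$ lie in a compact subset of $(0,\infty)$. Then this map parameterises a complete convex surface $S$, whose radii are those eigenvalues, and $w(\nu)=\sup_S\langle\cdot,\nu\rangle$.

Write $\nu=(\xi,1)/\sqrt{1-|\xi|^2}$ and $\hat w(\xi)=\sqrt{1-|\xi|^2}\,w(\nu)$. Then $\hat w$ is the Legendre transform of the height function of $S$, and its radial boundary values are $\phi_S$. For any $w$, the bilinear form associated with $B(w)$ is $D^2\hat w/\sqrt{1-|\xi|^2}$. Hence
\begin{equation}\label{e:hol}|B(w)|\leq C\quad\Longrightarrow\quad|D^2\hat w|\leq C(1-|\xi|^2)^{-3/2}.
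\end{equation}

We use the following theorem of Bonsante and Seppi \cite{bs}: {\it a function is Zygmund iff it is the null support function of a convex entire surface with $K=-1$ and bounded principal curvatures.}

\begin{Thm}\label{t:zyg}
Every Zygmund function $\phi$ is the null support function of an entire solution with bounded principal curvatures.
\end{Thm}
\begin{proof}
The surface with $K=-1$ just mentioned is complete, and its Gauss map is a bi-Lipschitz diffeomorphism onto $\Hy$. Let $w_0$ be its support function. Then $B(w_0)$ is bounded, and so is $\nabla B(w_0)$, by (E) applied over each tangent plane.

Let $C^{k,\gamma}$ denote the spaces of functions on $\Hy$ with finite uniform H\"older norm. For $s\in[0,1]$ we seek $v\in C^{2,\gamma}$ such that, with $w=sw_0+v$, the eigenvalues of $B(w)$ lie in a compact subset of $(0,\infty)$ and satisfy $r_2=R(r_1)$. Such a $w$ is smooth by elliptic regularity. It gives an entire solution with null support function $s\phi$, since $v$ is bounded. For $s=0$ we take $v=-1/\alpha$.

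The set of solvable $s$ is open. Indeed, write the equation in the form (\ref{e:psi}), with $B(w)$ in place of $A$. Its linearisation is
\[
\dot v\longmapsto\tr\left(a\,\nabla^2\dot v\right)-(\tr a)\,\dot v ,
\]
where $a$ is uniformly positive definite and of class $C^\gamma$. This map $C^{2,\gamma}\to C^\gamma$ is injective by Omori's maximum principle \cite{omori}. It is surjective, as one sees by solving Dirichlet problems on large discs and using the maximum principle and Schauder estimates.

To show that the set is closed, we prove uniform bounds. As $r_1\leq1/\alpha\leq r_2$, Omori's principle applied to $\pm v$ gives $|v|\leq1/\alpha+\sup|B(w_0)|$.

Consider any sequence of these solutions $S_n$, with parameters $s_n$, and any points $\nu_n\in\Hy$. Apply isometries of $\E$ which make $\nu_n$ vertical and make $s_nw_0$ vanish to first order at $\nu_n$. By (\ref{e:hol}), the transformed functions $s_n\hat w_0$ are bounded in $C^{1/2}$ of the closed disc. So a subsequence of the $\phi_{S_n}$ converges uniformly to a continuous function $\phi_\infty$. After vertical translations tending to zero, we are in the setting of Section \ref{s:lim} with $D=D_{\phi_\infty}$. Since $u_n\geq\sqrt{x^2+y^2}-C$, the points of $S_n$ with normal $\nu_n$ stay bounded. We call the resulting surface $S$ a {\it normalised limit}.

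For a domain $D'$, put $w_{D'}(\nu)=\sup_{D'}\langle\cdot,\nu\rangle$. We claim that there is $\delta>0$ such that each of our solutions $S'$, with support function $w$, satisfies
\begin{equation}\label{e:gap}
w\leq w_{D_{S'}}-\delta\qquad\mbox{on }\Hy .
\end{equation}
If not, some normalised limit contains a lowest point of $\overline D$. But $\partial D$ is the graph of
\[
(x,y)\longmapsto\max_\theta\left(x\cos\theta+y\sin\theta-\phi_\infty(\theta)\right),
\]
and at a minimum of this function at least two values of $\theta$ attain the maximum. This contradicts Proposition \ref{p:edge}, and the claim follows.

By (\ref{e:gap}), every point $p$ of a normalised limit $S$ satisfies $\langle p,\nu\rangle\leq w_D(\nu)-\delta$ for all $\nu$. Suppose that $\langle p,n_\theta\rangle=\phi_\infty(\theta)$ for some $\theta$. The convex function $\hat w_D(\xi)-\langle p,(\xi,1)\rangle$ is finite at $0$ and vanishes at $(\cos\theta,\sin\theta)$. Along that radius it is therefore $O(1-|\xi|)$, and so $w_D(\nu)-\langle p,\nu\rangle\to0$. This is impossible, so $S\subset D$.

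By Theorem \ref{t:lim} the convergence to $S$ is smooth. Thus $B(w)$, its inverse and its first derivative are bounded at the points $\nu_n$ along the subsequence. As the solutions and the points were arbitrary, these tensors are uniformly bounded. So the functions $v$ are uniformly bounded in $C^3$, and the set of solvable $s$ is closed. It therefore contains $s=1$.
\end{proof}

\subsection{Classification}

\begin{Main}
Let $\alpha>0$. An entire solution is determined by its null support function.
\begin{enumerate}
\item[(a)] If $0\in I$, the functions that occur are exactly the lower semicontinuous ones that are finite at two points or more, and every entire solution is complete.
\item[(b)] If $0\notin I$, the functions that occur are finite at three points or more. Every such lower semicontinuous function occurs iff (\ref{e:A}) holds.
\end{enumerate}
\end{Main}
\begin{proof}
Entire solutions are convex by Main Theorem 1, so uniqueness follows from Corollary \ref{c:comp}. In particular, a solution $S$ is invariant under every isometry that preserves $D_S$. By Lemma \ref{l:time}, $\phi_S$ is finite at two points or more.

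We begin with (b). If $D_S$ were a wedge, $S$ would be invariant under translation along its edge. Then $\lambda_2=0$, which is excluded.

Assume (\ref{e:A}), and let $\phi$ be finite at three points or more. Choose smooth functions $\phi_n$ increasing to $\phi$. Since (\ref{e:B}) holds, Theorem \ref{t:zyg} gives solutions $S_n$ with null support functions $\phi_n$. Their domains increase to $D_\phi$. By Proposition \ref{p:inside} and Theorem \ref{t:lim}, a subsequence converges to an entire solution with null support function $\phi$.

Conversely, let $\phi(0)=-\sqrt2$ and $\phi=0$ elsewhere. Then $D_\phi$ is the part of the future cone of the origin where $U>1$, and it is invariant under null rotations. A solution with this domain has the form (\ref{e:null}) on $U>1$. Since it is closed and does not meet the plane $U=1$, we have $\psi\to\infty$, and hence $\sigma\to\infty$, as $U\to1$. By (\ref{e:null2}), $r_2\geq e^\sigma$ is unbounded, so $I=(0,\infty)$. Moreover $r_1\leq R(e^\sigma)$, so
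\[
\int^\infty R(e^\sigma)e^\sigma d\sigma\geq2\int^\infty d\psi=\infty .
\]
This is (\ref{e:A}).

For (a), put $\beta=f(0)>0$. A convex solution has $0\leq\lambda_i\leq\beta$, so it is complete. Each wedge is the domain of a solution congruent to the cylinder $t=\sqrt{\beta^{-2}+y^2}$.

For the other domains, let $R(r)=1/f(1/r)$ for $r>1/\beta$, and consider the relation
\begin{equation}\label{e:shift}
r_2=R(r_1+1/\beta)-1/\beta ,\qquad r_1>0 .
\end{equation}
It is elliptic, with interval $(0,\infty)$. Since $f(\beta)=0$ and $f'(\beta)<0$, its right hand side is asymptotic to $C/r_1$ as $r_1\to0$, so it satisfies (\ref{e:A}). By (b) it has an entire solution for each $\phi$ that is finite at three points or more. By Lemma \ref{l:par}, the parallel surface at distance $1/\beta$ solves the original relation and has the same null support function.
\end{proof}

\subsection{Spatially compact spacetimes}

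Mess \cite{mess} proved that each flat spatially compact spacetime is the quotient of a regular domain by a group of isometries. He also constructed, from a simple closed geodesic with any weight $\ell>0$, an example for which the boundary of the domain contains a space-like segment of length $\ell$.

\begin{Main}
Let $\alpha>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] Either $0\in I$, or (\ref{e:B}) holds.
\item[(b)] Every Zygmund function is the null support function of an entire solution.
\item[(c)] Every flat spatially compact spacetime contains a Cauchy surface that is a solution.
\end{enumerate}
\end{Main}
\begin{proof}
That (a) implies (b) follows from Main Theorem 2 if $0\in I$, and from Theorem \ref{t:zyg} otherwise.

Assume (b), and let the spacetime be a quotient of $D_\phi$. By Barbot, B\'eguin and Zeghib \cite{bbz} it has a convex Cauchy surface with $K=-1$. The lift of this surface has bounded principal curvatures, so $\phi$ is Zygmund. The solution with null support function $\phi$ is invariant under the group, by uniqueness. Its domain of dependence is $D_\phi$, so its quotient is a Cauchy surface. This proves (c).

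Finally, suppose that (a) fails. By Proposition \ref{p:neck}, $L(r)\leq L_0$ for all $r$. Take a spacetime whose domain $D$ has in its boundary a space-like segment of length $2L_0$, with midpoint $o$. If (c) held, the Cauchy surface would lift to a complete solution $S$ with $D_S=D$. Let $\nu\in\Hy$ be orthogonal to the segment. Its translate by $r\nu$ lies in $D$, so $o+2r\nu\in S^+$ for all small $r>0$, by Corollary \ref{c:seg}. Hence $o\in S^+\subset D$, which is absurd.
\end{proof}

\subsection{Foliations}

Dilating a relation does not affect (\ref{e:A}) or (\ref{e:B}). Each relation therefore defines a time function on the domains in which it can be solved. This extends the foliations by surfaces of constant mean or Gauss curvature found in \cite{amt,bbz,bss1,bss2}.

\begin{Cor}
Let $\alpha>0$. Suppose either that $\phi$ is finite at three points or more and that $0\in I$ or (\ref{e:A}) holds, or that $\phi$ is Zygmund and (\ref{e:B}) holds. For $\mu>0$, let $S_\mu$ be the entire surface with null support function $\phi$ on which $\mu\lambda_2=f(\mu\lambda_1)$. Then the surfaces $S_\mu$ are pairwise disjoint, depend continuously on $\mu$, and fill $D_\phi$.
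\end{Cor}
\begin{proof}
The radii of $S_\mu$ lie in $\mu\mathcal{R}$. By Theorem \ref{t:comp}, the height function $u_\mu$ is non-decreasing in $\mu$. It is strictly increasing, because at a point of contact the upper surface would have radii no larger than those of the lower one.

Fix $\mu_0$ and $\epsilon>0$. By compactness of $\mathcal{R}$, if $\mu$ and $\mu'$ are close to $\mu_0$, then no point of $\mu'\mathcal{R}$ is greater than or equal, in both coordinates, to a point of $\mu\mathcal{R}+(\epsilon,\epsilon)$. Theorem \ref{t:comp} then puts the parallel surface $S_\mu^\epsilon$ on or above $S_{\mu'}$. By (\ref{e:par}) this gives $u_{\mu'}\leq u_\mu+\epsilon$, and continuity follows.

As $\mu\to0$, the surfaces descend to $\partial D_\phi$ by Lemma \ref{l:time}. For the other limit, choose $\phi_*\geq\phi$ as follows. In the first case let $\phi_*$ agree with $\phi$ at three points where it is finite, and be infinite elsewhere. In the second let $\phi_*$ be constant. After a translation, $\phi_*$ takes only the values $0$ and $+\infty$. Let $u_*$ be the solution of (\ref{e:rel}) with this null support function, so that $u_*(0,0)>0$. Corollary \ref{c:comp} gives $u_\mu(x,y)\geq\mu\,u_*(x/\mu,y/\mu)$, which tends to infinity with $\mu$.
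\end{proof}

\end{document}
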